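\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypo}{Hypothesis}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\newcommand{\tV}{\widetilde{\mathsf V}}
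\newcommand{\Bd}{\mathcal B}
\newcommand{\cH}{\overline{\mathcal H}}
\newcommand{\nil}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title{Howe's conjecture and homogeneity for $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Howe's finiteness conjecture for every reductive symmetric space $G/H$ over a nonarchimedean local field of characteristic not $2$: at any fixed level, the $H$-invariant distributions with support in a given set that is compact modulo $H$ span a finite dimensional space. We show that this statement is false for general spherical varieties. Under mild hypotheses, we also prove that the germ expansion of a relative character is valid on the whole domain prescribed by the depth of the representation. Both theorems come from descents in relative cocenters over $\ZZ[\frac1p]$.
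\end{abstract}

\maketitle

\section*{\bf Introduction}

\subsection{} Let $G$ be a connected reductive group over a nonarchimedean local field $F$ of residual characteristic $p$. Two finiteness properties underlie invariant harmonic analysis on $G$.

The first is Howe's conjecture \cite{Ho1}. For $\Omega\subset G$ compact and $K\subset G$ a compact open subgroup, it says that the invariant distributions supported on the conjugates of $\Omega$ restrict to a finite dimensional space of linear forms on $C_c(K\backslash G/K)$. The Lie algebra version is due to Howe \cite{Ho2} and Harish-Chandra \cite{HC}. The version on the group was proved by Clozel \cite{Cl} in characteristic zero and by Barbasch and Moy \cite{BM2} in general. He \cite{He} extended it to twisted conjugation and to coefficients in $\ZZ[\frac1p]$.

The second is homogeneity. Near the identity, a character is the Fourier transform of a distribution on the nilpotent cone \cite{Ho2,HC}. Hales, Moy and Prasad (see \cite{MP}) conjectured that, for a representation of depth $\rho$, this holds on all of $\fg_{\rho^+}$. Under restrictions on $p$, this was proved by Waldspurger \cite{Wa} and DeBacker \cite{De}. For other base points and for modular coefficients, see \cite{AK} and \cite{Ts}.

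\subsection{} In the relative trace formula, conjugacy classes are replaced by double cosets $H\backslash G/H$, and characters by relative characters. The basic case is that of a symmetric space, where $H$ is the fixed group of an involution $\theta$. Write $\fg=\fh\oplus\fs$ for the eigenspaces of $\theta$.

In characteristic zero, Rader and Rallis \cite{RR} proved Howe's conjecture on the tangent space $\fs$. They also obtained a germ expansion of relative characters on an unspecified neighborhood of the base point. Hakim \cite{Hak} had earlier developed this theory for Galois involutions. Beyond symmetric spaces, one has the bound on wave front sets in \cite{AGS} and the truncated expansion in \cite{Zh}. To our knowledge, the following questions have remained open.
\begin{enumerate}
\item Does Howe's conjecture hold on $G/H$ itself, as it does on a group? Does it hold on every spherical variety?
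\item Does the germ expansion of a relative character of depth $\rho$ hold on all of $\fs\cap\fg_{\rho^+}$?
\end{enumerate}

\subsection{} We approach these questions through the idea that drives the work of He and Kim \cite{HK}. One works with test functions modulo the relations that invariant distributions satisfy, that is, in a cocenter. There the characteristic function of a coset equals its average over a pro-$p$ group. A well chosen average has the same depth with respect to a new point of the building, and the new point is better placed. Repeating this descent leads to a small spanning set, and only $p$ has to be inverted.

A piece of linear algebra shows why involutions allow such a descent. Let $\mu$ be a cocharacter of a $\theta$-stable torus, and write $\fg(\mu>0)$ for the sum of its positive weight spaces. If a root is positive on $\mu+\theta\mu$, then it or its image under $\theta$ is positive on $\mu$. Since $X=(X+\theta X)-\theta X$, we get
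\begin{equation}\label{eq:toy}
\fg(\mu+\theta\mu>0)\ \subset\ \fh+\fg(\mu>0).
\end{equation}
At a point of $G/H$ far out in the direction $\mu$, the stabilizer nearly contains the unipotent group with Lie algebra $\fg(\mu>0)$. So \eqref{eq:toy} says that averaging over $H$ supplies all the invariance needed to move in the direction $\mu+\theta\mu$.

\subsection{} Our first theorem allows two different involutions. Assume that $\operatorname{char}F\ne2$. For $i=1,2$, let $\theta_i$ be an involution of $G$, let $H_i$ be an open subgroup of finite index in $G^{\theta_i}$, and let $\chi_i$ be a smooth character of $H_i$. The coefficients lie in any field of characteristic different from $p$.

\begin{theoremA}[Theorem \ref{thm:finite} \& Corollary \ref{cor:howe}]\label{thmA}
Let $\Omega\subset G$ be compact and let $K\subset G$ be a compact open subgroup. Consider the distributions on $G$ that transform under $H_1\times H_2$ by $\chi_1\otimes\chi_2$ and are supported in the closure of $H_1\Omega H_2$. Their restrictions to $C_c(K\backslash G)$ form a finite dimensional space.
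\end{theoremA}

There is no condition on $p$ or on the ramification of $G$. For $\theta_1=\theta_2$ this is Howe's conjecture on $G/H$. Applied to $G\times G$, the theorem gives the corresponding statement for $G$-invariant distributions on $G/H\times G/H$, and it recovers the ordinary and twisted conjectures on $G$ when $\operatorname{char}F\neq2$. In contrast, we show in Proposition \ref{prop:GGP} that the statement fails for the spherical pair $(GL_3\times GL_2,\,GL_2)$. This answers both parts of question (1).

For question (2), let $H=G^\theta$, and let the coefficient field be algebraically closed.

\begin{theoremA}[Theorem \ref{thm:germ}]\label{thmB}
Assume the hypotheses of \S\ref{subsec:hyp}. Let $\Theta$ be a relative character of an irreducible admissible representation of depth $\rho$, pulled back to $\fs\cap\fg_{\rho^+}$ by the (mock) exponential map. On this whole set, $\Theta$ is the Fourier transform of a unique equivariant distribution on the nilpotent cone of $\fs^*$.
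\end{theoremA}

The hypotheses on $G$ hold for all classical groups when $p$ is odd, and $F$ may have positive characteristic. We make no claim about question (2) outside these hypotheses.

In the group case, the proof in \cite{De} ends by matching a spanning set with the basis of nilpotent orbital integrals. This is not possible on a symmetric space, because a nilpotent orbit need not contribute an invariant distribution (see \S\ref{subsec:torus}). We show instead that the cocenter of each depth surjects onto the cocenter of every larger depth. Multiplication by a uniformizer identifies the cocenters of depths $r$ and $r+1$. Since they are finitely generated, the surjections must be isomorphisms.

\subsection{} In \S\ref{sec:prelim} we define relative cocenters and a displacement function on $G$. In \S\ref{sec:infty} we study sequences in a bounded set of double cosets whose displacement tends to infinity. In \S\ref{sec:descents} we carry out the descent and prove Theorem \ref{thmA}. Displacement functions were introduced into this subject by Barbasch and Moy \cite{BM2}, and were used in \cite{De} and \cite{HK}. Finding the direction of descent by a compactness argument goes back to \cite{Ho2,HC}.

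In \S\ref{sec:hom} we prove Theorem \ref{thmB}. Lemma \ref{lem:span} is DeBacker's descent and recovery \cite{De}, written in the cocenter as in \cite{HK}. The functions in Lemma \ref{lem:surj} resemble the generalized Gelfand--Graev test functions of \cite{BM1} and \cite{CO}. In \S\ref{sec:ex} we give two examples.

\subsection*{\bf Notation and Conventions}

Throughout, $\operatorname{char}F\neq2$. We write $\mathcal O$ for the ring of integers, $\varpi$ for a uniformizer, and $k$ for the residue field, of order $q$. Bold letters denote algebraic groups over $F$. The corresponding Roman and Gothic letters denote their groups of $F$-points and their Lie algebras. Involutions are defined over $F$. Their fixed groups are smooth, with reductive identity component.

Functions take values in a commutative Noetherian $\ZZ[\frac1p]$-algebra $R$, and $\one_U$ is the characteristic function of $U$. A character is smooth if its kernel is open.

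For a cocharacter $\lambda$ of a reductive group, $P(\lambda)$ is the parabolic subgroup whose Lie algebra is the sum of the weight spaces of weight $\ge0$. For a split torus $\bA$, we define $\log:A\to X_*(\bA)\otimes\RR$ by $|\alpha(a)|=q^{\langle\alpha,\log a\rangle}$. Thus $\log\lambda(\varpi^{-1})=\lambda$.

Let $\Bd$ be the reduced building of $G$, with a CAT(0) metric $d$ that is invariant under all $F$-automorphisms of $\bG$. An element $a$ of a maximal split torus translates the apartment of that torus by the image of $\log a$. We fix a point $o\in\Bd$.

\section{\bf Preliminaries}\label{sec:prelim}

In \S\S\ref{sec:prelim}--\ref{sec:descents}, we fix $\theta_i$, $H_i$ and smooth characters $\chi_i:H_i\to R^\times$ as in the introduction. We put $\bH=(\bG^{\theta_1})^\circ$ and $\fh_i=\fg^{\theta_i}$.

\subsection{Relative cocenters}

Let $Y\subset G$ be closed, with $H_1YH_2=Y$.

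\begin{definition}
The \emph{relative cocenter} $\cH(Y)$ is the quotient of $C_c^\infty(Y)$ by the span of the functions
\[
\one_{h_1Uh_2}-\chi_1(h_1)\chi_2(h_2)\one_U ,
\]
where $U\subset Y$ is compact and open in $Y$ and $h_i\in H_i$. For a compact open subgroup $K\subset G$, we let $\cH_K(Y)$ be the image of $C_c(K\backslash G)$ in $\cH(Y)$ under restriction.
\end{definition}

We write $\equiv$ for equality in $\cH(G)$. The dual $J(Y)$ of $\cH(Y)$ is the module of equivariant distributions supported in $Y$. If $R$ is a field, then the restriction of $J(Y)$ to $C_c(K\backslash G)$ is the dual of $\cH_K(Y)$.

\begin{definition}
The set $Y$ is \emph{bounded} if every $H_1\times H_2$-invariant regular function on $\bG$ is bounded on $Y$.
\end{definition}

For instance, the closure of $H_1\Omega H_2$ is bounded when $\Omega$ is compact.

\subsection{Congruence subgroups}

Choose a maximal split torus $\bS_H$ of $\bH$ and a special vertex in its apartment. Let $\mathcal K$ be the corresponding parahoric group scheme. Choose a closed embedding $\bG\subset GL(W)$ and a lattice $L\subset W$ that is stable under $\mathcal K$. Such a lattice exists because $\mathcal K$ is flat and affine. Put
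\[
\Lambda_n=\varpi^n\End(L)\quad(n\in\ZZ),\qquad K_n=G\cap(1+\Lambda_n)\quad(n\ge1).
\]
The $K_n$ are open normal subgroups of the pro-$p$ group $K_1$. For $n\ge2c>0$, the map $g\mapsto g-1$ is an injective homomorphism $K_{n-c}/K_n\to\Lambda_{n-c}/\Lambda_n$.

Let $\mathbf M\subset\bG$ be a smooth closed subgroup, and fix $c$. Since $M$ is a submanifold of $\End(W)$ with tangent space $\mathfrak m$ at $1$, we have for all large $n$
\begin{equation}\label{eq:tangent}
\{g-1: g\in M\cap K_{n-c}\}+\Lambda_n=(\mathfrak m\cap\Lambda_{n-c})+\Lambda_n .
\end{equation}

We say that a cocharacter \emph{grades} $L$ if $L$ is the sum of its intersections with the weight spaces.

\begin{lemma}\label{lem:grade}
Let $\lambda$ be an $F$-cocharacter of $\bH$. There is $u\in \bH(F)\cap P(\lambda)$ such that $u\lambda u^{-1}$ grades $L$.
\end{lemma}

\begin{proof}
Write $\lambda=h\lambda_0h^{-1}$ with $h\in\bH(F)$ and $\lambda_0\in X_*(\bS_H)$. The cocharacter $\lambda_0$ extends to $\mathcal K$, so it grades $L$. By the Iwasawa decomposition, $h=\kappa b$ with $\kappa\in\mathcal K(\mathcal O)$ and $b\in P(\lambda_0)$. Then $u=\kappa h^{-1}=hb^{-1}h^{-1}$ lies in $P(\lambda)$, and $u\lambda u^{-1}=\kappa\lambda_0\kappa^{-1}$ grades $L$.
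\end{proof}

\subsection{Polar decomposition and displacement}\label{subsec:polar}

We use two structural results, both valid in characteristic not $2$.

\begin{enumerate}
\item[(P)] (Benoist--Oh \cite[Theorem 1.1]{BO}; see also \cite{DS}.) There are a compact set $C\subset G$ and finitely many split tori $\bA$, each inverted by $\theta_2$, such that $G$ is the union of the sets $CAH_2$.
\item[(T)] (Helminck--Wang \cite[Lemma 2.4]{HW}.) Every parabolic $F$-subgroup of $\bG$ contains a $\theta_1$-stable maximal split torus of $\bG$.
\end{enumerate}
In (P), one passes from $G^{\theta_2}$ to $H_2$ by enlarging $C$ and conjugating the tori by coset representatives.

For $g\in G$, let $\theta_g=\Int(g)\circ\theta_2\circ\Int(g)^{-1}$. This involution acts isometrically on $\Bd$. Its fixed point nearest to $o$ is the midpoint of $[o,\theta_go]$.

\begin{definition}
The \emph{displacement} of $g$ is
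\[
\delta(g)=\dist(o,\Bd^{\theta_g})=\tfrac12\,d(o,\theta_go).
\]
\end{definition}

For $h\in G$ and $h_2\in H_2$, we have
\begin{equation}\label{eq:delta}
\delta(h^{-1}gh_2)=\dist(ho,\Bd^{\theta_g}).
\end{equation}
In particular, $\delta$ is left invariant under the stabilizer of $o$, which contains $K_n$ for large $n$. If $g=\omega ah_2$ as in (P), then
\begin{equation}\label{eq:thetag}
\theta_g=\Int(\omega a^2)\circ\theta_2\circ\Int(\omega)^{-1}.
\end{equation}
So the distance from $\theta_go$ to $\omega a^2o$ is bounded independently of $g$.

\begin{lemma}\label{lem:core}
Let $Y$ be bounded and let $\delta_0\ge0$. Let $\mathbf Z$ be the maximal central split torus of $\bG$. There is a compact set $C'\subset G$ such that
\[
\{g\in Y:\delta(g)\le\delta_0\}\subset (Z\cap H_1)\,C'H_2 .
\]
\end{lemma}

\begin{proof}
Put $\mathfrak a=X_*(\mathbf Z)\otimes\RR$. Let $g=\omega ah_2$ lie in the set on the left. By \eqref{eq:thetag}, $\log a$ is bounded modulo $\mathfrak a$. Hence $g\in zC''H_2$, with $z\in Z$ and $C''$ a fixed compact set.

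Let $\nu$ be an $F$-character of $\bG$ inverted by both involutions. Then $\nu^{2}$ and $\nu^{-2}$ are $H_1\times H_2$-invariant, so they are bounded on $Y$. Thus $\langle\nu,\log z\rangle$ is bounded. The common kernel of these $\nu$ in $\mathfrak a$ is $\mathfrak a^{\theta_1}+\mathfrak a^{\theta_2}$, and $\log(Z\cap H_i)$ is a lattice in $\mathfrak a^{\theta_i}$. Therefore $z$ lies in a fixed compact set modulo $(Z\cap H_1)(Z\cap H_2)$.
\end{proof}

\section{\bf Double Cosets at Infinity}\label{sec:infty}

In this section, $Y$ is bounded and $(g_j)$ is a sequence in $Y$ with $\delta(g_j)\to\infty$. We pass to subsequences freely.

\subsection{The limiting parabolic subgroup}

None of the statements below changes if $g_j$ is multiplied on the right by an element of $H_2$. By (P), we may therefore assume the following.
\begin{itemize}
\item $g_j=\omega_ja_j$, where $\omega_j\to\omega$ in $G$ and the $a_j$ lie in one split torus $A$ inverted by $\theta_2$.
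\item All $\log a_j$ lie in the closure of one chamber for the nonzero weights of $\bA$ on $\fg$.
\item Modulo the center, $\log a_j$ tends to infinity, and its direction tends to a unit vector $\mu_0$.
\end{itemize}

Let $P_0=P(\mu_0)$, with unipotent radical $U_0\ne1$. Put $P=\omega P_0\omega^{-1}$ and $U=\omega U_0\omega^{-1}$.

Let $p_j$ be the midpoint of $[o,\theta_{g_j}o]$. By \eqref{eq:thetag}, the points $\theta_{g_j}o$ converge in the visual compactification of $\Bd$. Their limit $\xi$ is the translate by $\omega$ of the boundary point with direction $\mu_0$. The points $p_j$ have the same limit, and the stabilizer of $\xi$ is $P$.

The next lemma says that the groups $g_jH_2g_j^{-1}$ approximate $U$, uniformly in the level. Its proof is the open orbit argument familiar from \cite{KT} and \cite{La}.

\begin{lemma}\label{lem:stab}
For every $c\ge1$, there are $j_0$ and $n_0$ such that for $j\ge j_0$ and $n\ge n_0$,
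\[
U\cap K_{n-c}\ \subset\ g_j(\ker\chi_2)g_j^{-1}\cdot K_n .
\]
\end{lemma}

\begin{proof}
Let $Q$ be the parabolic subgroup whose Lie algebra $\fq$ is the sum of the $\bA$-weight spaces with weight $\le0$ on the chosen chamber. Since $\theta_2$ exchanges opposite weight spaces, $\fh_2+\fq=\fg$. Thus the product map $G^{\theta_2}\times Q\to G$ is a submersion at the identity. As $\ker\chi_2$ is open in $G^{\theta_2}$, there is $c_0$ such that
\begin{equation}\label{eq:open}
K_m\subset(\ker\chi_2)\cdot(Q\cap K_{m-c_0})\qquad\text{for all large }m .
\end{equation}

Let $\bA$ act on $\End(W)$ by conjugation. The weights occurring in an element of $Q$ are sums of weights on $\fq$, so they are $\le0$ on every $\log a_j$. Hence conjugation by $a_j$ is bounded on the span of $Q$, uniformly in $j$. After enlarging $c_0$, we may assume for all $j$ and all large $m$ that
\[
a_j(Q\cap K_m)a_j^{-1}\subset K_{m-c_0},
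\]
and that conjugation by $\omega^{-1}$ or by $\omega_j$ maps $K_m$ into $K_{m-c_0}$.

For $u_0\in U_0$, the weights occurring in $u_0-1$ are nonempty sums of weights on $\fu_0$, so they are positive on $\mu_0$. On the sum of these weight spaces, conjugation by $a_j^{-1}$ tends to zero. Thus there is $j_0$, independent of $n$, such that for $j\ge j_0$
\[
a_j^{-1}(U_0\cap K_{n-c-c_0})a_j\subset K_{n+3c_0}\qquad\text{and}\qquad\omega_j\omega^{-1}\in K_c .
\]

Now let $u\in U\cap K_{n-c}$ and $u_0=\omega^{-1}u\omega$. By \eqref{eq:open}, we can write $a_j^{-1}u_0a_j=yb$ with $y\in\ker\chi_2$ and $b\in Q\cap K_{n+2c_0}$. Then $g_jbg_j^{-1}\in K_n$, so
\[
\omega_ju_0\omega_j^{-1}\in g_jyg_j^{-1}K_n .
\]
The left side is the conjugate of $u$ by $\omega_j\omega^{-1}\in K_c$. It therefore lies in $uK_n$.
\end{proof}

\subsection{The direction of descent}

The boundedness of $Y$ enters through the following lemma.

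\begin{lemma}\label{lem:nonopp}
We have $\theta_1(\fu)\cap\fp\neq0$.
\end{lemma}

\begin{proof}
Let $l=\dim\fu$ and $e_j=\det(\Ad(a_j^2)|\fu_0)$. Then $|e_j|\to\infty$. The weight of the line $\bigwedge^l\fu_0$ is strictly larger on $\mu_0$ than all weights on its complement $\theta_2(\fp_0)\wedge\bigwedge^{l-1}\fg$. So $e_j^{-1}\bigwedge^l\Ad(a_j^2)$ converges to the projection onto this line along this complement.

By \eqref{eq:thetag}, the operators $e_j^{-1}\bigwedge^l(\theta_1\theta_{g_j})$ then converge to an operator $E$ of rank one, with
\[
\operatorname{im}E=\textstyle\bigwedge^l\theta_1(\fu),\qquad\ker E=\fp\wedge\bigwedge^{l-1}\fg .
\]
The function $g\mapsto\operatorname{tr}\bigwedge^l(\theta_1\theta_g)$ is regular and $H_1\times H_2$-invariant, so it is bounded on $Y$. Hence $\operatorname{tr}E=0$. For an operator of rank one, this means that $\operatorname{im}E\subset\ker E$. Thus $\theta_1(\fu)\to\fg/\fp$ is not injective.
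\end{proof}

\begin{proposition}\label{prop:direction}
There is $h\in H_1$ such that
\begin{enumerate}
\item $h(\fg\cap\Lambda_0)h^{-1}\subset\Lambda_0+\fh_1+\fu$;
\item $\delta(h^{-1}g_j)\le\delta(g_j)-1$ for all large $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (T), $P$ contains a $\theta_1$-stable maximal split torus $S$. The point $\xi$ lies at infinity in its apartment. Let $\mu$ be the corresponding unit vector, so that $\fp=\fg(\mu\ge0)$ and $\fu=\fg(\mu>0)$. By Lemma \ref{lem:nonopp}, $\theta_1\mu\ne-\mu$. Therefore
\[
(\mu+\theta_1\mu,\ \mu)=1+(\theta_1\mu,\mu)>0 .
\]
The fixed space of $\theta_1$ and the root hyperplanes are rational. So there is $\lambda\in X_*(\bS)^{\theta_1}$ with $(\lambda,\mu)>0$ on which every root has the same sign as on $\mu+\theta_1\mu$. It is a cocharacter of $\bH$, and by \eqref{eq:toy}
\[
\fg(\lambda>0)\subset\fh_1+\fu .
\]

Let $\lambda'=u\lambda u^{-1}$ be as in Lemma \ref{lem:grade}, and put $h_m=\lambda'(\varpi^{-m})$ for $m\ge1$. We have $\fg(\lambda'>0)=\fg(\lambda>0)$, and $\fg\cap\Lambda_0$ is graded by $\lambda'$. Conjugation by $h_m$ preserves the parts of $\fg\cap\Lambda_0$ of weight $\le0$. So (1) holds for every $h_m$.

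Let $\beta$ be the Busemann function of $\xi$ with $\beta(o)=0$. Then $d(z,p_j)-d(o,p_j)\to\beta(z)$ for every $z\in\Bd$; see \cite[Chapter II.8]{BH}. Since $p_j\in\Bd^{\theta_{g_j}}$ and $\delta(g_j)=d(o,p_j)$, equation \eqref{eq:delta} gives
\[
\limsup_j\ \bigl(\delta(h_m^{-1}g_j)-\delta(g_j)\bigr)\le\beta(h_mo).
\]
As $u\in P(\lambda)$, the elements $\lambda(\varpi^m)u\lambda(\varpi^{-m})$ remain bounded. So $h_mo$ stays within a bounded distance of $\lambda(\varpi^{-m})o$. The function $\beta$ is $1$-Lipschitz, and on the apartment of $S$ it is affine with gradient $-\mu$. Hence
\[
\beta(h_mo)=-m(\lambda,\mu)+O(1).
\]
Take $h=h_m$, where $m$ is so large that $\beta(h_mo)<-1$ and so divisible that $h_m\in H_1$.
\end{proof}

\section{\bf Descents}\label{sec:descents}

\subsection{One step of the descent}

The point of the next proposition is that the level $K_n$ is the same on both sides, so that the step can be repeated any number of times.

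\begin{proposition}\label{prop:step}
Let $Y$ be bounded. For every sufficiently large $n$, there is $\delta_0$ with the following property. If $g\in Y$ and $\delta(g)>\delta_0$, then
\[
\one_{K_ng}\equiv\sum_i c_i\one_{K_ng'_i}
\]
for finitely many $c_i\in R$ and $g'_i\in G$ with $\delta(g'_i)\le\delta(g)-1$.
\end{proposition}

\begin{proof}
Otherwise there are $n_j\to\infty$ and $g_j\in Y$ with $\delta(g_j)\to\infty$, such that $\one_{K_{n_j}g_j}$ has no such expression. Apply \S\ref{sec:infty} to $(g_j)$ to get $U$ and $h$. By Proposition \ref{prop:direction}(1), we can choose $c\ge1$ such that $h^{\pm1}\Lambda_0h^{\mp1}\subset\Lambda_{-c}$ and
\begin{equation}\label{eq:lattice}
h(\fg\cap\Lambda_0)h^{-1}\subset\Lambda_0+(\fh_1\cap\Lambda_{-c})+(\fu\cap\Lambda_{-c}).
\end{equation}
With $h$ and $c$ fixed, take $j$ large, and write $n=n_j$ and $g=g_j$. Put $K'=hK_nh^{-1}\subset K_{n-c}$.

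Let $\kappa\in K'$. By \eqref{eq:tangent} for $\bG$, with $n+c$ in place of $n$,
\[
\kappa-1\in h(\fg\cap\Lambda_n)h^{-1}+\Lambda_n .
\]
Multiply \eqref{eq:lattice} by $\varpi^n$, and apply \eqref{eq:tangent} to $\bH$ and $\mathbf U$. We find that $\kappa\in y_1uK_n$, with $y_1\in\bH(F)\cap K_{n-c}$ and $u\in U\cap K_{n-c}$. Since $n$ is large, $y_1\in\ker\chi_1$. By Lemma \ref{lem:stab}, $uK_n=gy_2g^{-1}K_n$ for some $y_2\in\ker\chi_2$. As $K_n$ is normal in $K_{n-c}$, we obtain
\[
K_n\kappa g=y_1\,K_ng\,y_2,\qquad\text{so}\qquad\one_{K_n\kappa g}\equiv\one_{K_ng}.
\]

Now average over the $p$-group $K'K_n/K_n$. This gives
\[
\one_{K_ng}\equiv[K'K_n:K_n]^{-1}\,\one_{K'K_ng}.
\]
The set $K'K_ng$ is a finite disjoint union of cosets $K'\kappa_ig$ with $\kappa_i\in K_n$. Put $g_i'=h^{-1}\kappa_ig$. Then $K'\kappa_ig=hK_ng_i'$, so
\[
\one_{K'\kappa_ig}\equiv\chi_1(h)\one_{K_ng_i'} .
\]
Finally, $h^{-1}\kappa_ih\in K_{n-c}$ fixes $o$. So $\delta(g_i')=\delta(h^{-1}g)\le\delta(g)-1$ by Proposition \ref{prop:direction}(2). This contradicts the choice of $g_j$.
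\end{proof}

\subsection{Theorem A}

\begin{theorem}\label{thm:finite}
Let $Y$ be bounded, and let $K\subset G$ be a compact open subgroup. Then $\cH_K(Y)$ is a finitely generated $R$-module.
\end{theorem}

\begin{proof}
Choose $n$ and $\delta_0$ as in Proposition \ref{prop:step}, with $K_n\subset K$ and with $K_n$ fixing $o$. Since $R$ is Noetherian, it suffices to treat $K=K_n$.

A coset $K_ng$ that misses $Y$ has zero image in $\cH(Y)$. If it meets $Y$, we may take $g\in Y$ without changing $\delta(g)$. By Proposition \ref{prop:step} and induction, $\cH_{K_n}(Y)$ is therefore spanned by the $\one_{K_ng}$ with $g\in Y$ and $\delta(g)\le\delta_0$. By Lemma \ref{lem:core}, each of these is a multiple of some $\one_{K_ng'}$ with $g'\in C'$. There are finitely many such cosets.
\end{proof}

\subsection{Application to invariant distributions}

Part (1) below contains Theorem \ref{thmA}.

\begin{corollary}\label{cor:howe}
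Let $R$ be a field and let $K\subset G$ be a compact open subgroup.
\begin{enumerate}
\item If $Y$ is bounded, then the restriction of $J(Y)$ to $C_c(K\backslash G)$ is finite dimensional.
\item Let $Y_1\supset Y_2\supset\cdots$ be bounded, with intersection $Y_\infty$. For large $i$, the spaces $J(Y_i)$ and $J(Y_\infty)$ have the same restriction to $C_c(K\backslash G)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is the dual of Theorem \ref{thm:finite}. For (2), note that a function in $C_c^\infty(G)$ that vanishes on $Y_\infty$ vanishes on some $Y_i$. So $\cH_K(Y_\infty)$ is the direct limit of the $\cH_K(Y_i)$. These spaces are finite dimensional and the transition maps are surjective. Hence the system is eventually constant.
\end{proof}

Suppose that $Y_\infty$ is a fiber of the quotient map and the $Y_i$ are invariant neighborhoods of it. Then (2) is a germ expansion of orbital integrals, valid on one neighborhood for all test functions of level $K$, however large their support.

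\section{\bf Homogeneity and Relative Characters}\label{sec:hom}

In this section there is a single involution $\theta$. We put $H=G^\theta$ and write $\fg=\fh\oplus\fs$. We identify $\fs^*$ with the annihilator of $\fh$ in $\fg^*$.

We use the Moy--Prasad filtrations \cite{MP}, normalized so that $\varpi\fg_{x,r}=\fg_{x,r+1}$. Recall that $\fg^*_{x,r}$ consists of the linear forms that map $\fg_{x,(-r)^+}$ into $\varpi\mathcal O$. We write $\fg_{r^+}=\bigcup_x\fg_{x,r^+}$, and similarly for $G$.

\subsection{Hypotheses}\label{subsec:hyp}

Let $\sG$ be the reductive group over $\bar k$ with the same absolute root datum as $\bG$. Fix $\rho\ge0$ and smooth characters $\chi_1,\chi_2$ of $H$. Put $\chi=\chi_1\chi_2^{-1}$.

\begin{hypo}\label{hyp:p}
The prime $p$ is odd, $\bG$ splits over a tamely ramified extension, and $\sG$ is standard in the sense of \cite{Mc}. The last condition means that $p$ is good for $\sG$, that $\Lie\sG$ has a nondegenerate invariant bilinear form, and that $\sG$ is separably isogenous to a group with simply connected derived group.
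\end{hypo}

\begin{hypo}\label{hyp:chi}
The characters $\chi_1,\chi_2$ are trivial on $H\cap G_{x,0^+}$ for all $x\in\Bd^\theta$.
\end{hypo}

\begin{hypo}\label{hyp:exp}
We are given an $H$-equivariant map $e:\fg_{\rho^+}\to G_{\rho^+}$ with the following properties, for all $x\in\Bd^\theta$ and $s>\rho$. It maps $\fg_{x,s}$ onto $G_{x,s}$, it induces the Moy--Prasad isomorphism $\fg_{x,s}/\fg_{x,s^+}\cong G_{x,s}/G_{x,s^+}$, and
\[
e(X+Z)\in e(Z)e(X)G_{x,s^+}\qquad(X\in\fg_{x,\rho^+},\ Z\in\fg_{x,s}).
\]
\end{hypo}

Hypothesis \ref{hyp:p} holds for classical groups and for inner forms of $GL_n$ when $p$ is odd. It also holds for tame semisimple groups when $p$ is odd and very good. Hypothesis \ref{hyp:chi} allows unramified and quadratic characters.

Hypothesis \ref{hyp:exp} is a variant of the one in \cite[\S3.2]{De}, and it is used only in \S\ref{subsec:char}. One may take $e(X)=1+X$ for inner forms of $GL_n$, and $e(X)=(1+X/2)(1-X/2)^{-1}$ for classical groups. In characteristic zero one may take the exponential map if $\rho\ge\operatorname{val}(p)/(p-1)$.

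\subsection{Degenerate cosets}\label{subsec:deg}

Let $V$ be $\fs$ or $\fs^*$, and let $\widetilde V$ be $\fg$ or $\fg^*$ accordingly. For $x\in\Bd^\theta$ put $V_{x,r}=V\cap\widetilde V_{x,r}$, and let $V_r=\bigcup_{x\in\Bd^\theta}V_{x,r}$.

Since $p$ is odd, $H$ acts cocompactly on $\Bd^\theta$ by \cite{PY}. So the nilpotent cone
\[
\nil=\{u\in V:0\in\overline{Hu}\}
\]
equals $\bigcap_rV_r$. Covering a compact fundamental domain by small open sets also gives the following.

\begin{enumerate}
\item[(C)] For $r,s\in\RR$, there are $\epsilon>0$ and finitely many points $x_i\in\Bd^\theta$ such that every point of $\Bd^\theta$ is $H$-conjugate to a point $y$ with
\[
V_{y,s-\epsilon}\subset V_{x_i,s}\quad\text{and}\quad V_{x_i,r^+}\subset V_{y,r+\epsilon}\quad\text{for some }i .
\]
\end{enumerate}

Fix $x\in\Bd^\theta$. Let $\sG_x$ be the reductive quotient at $x$, and let $\sH_x=(\sG_x^\theta)^\circ$. Put $\sV_s=(V_{x,s}/V_{x,s^+})\otimes_k\bar k$, and define $\tV_s$, $\mathsf g_s$ and $\mathsf h_s$ in the same way. We call $v\in\sV_s$ \emph{degenerate} if $0$ lies in the closure of its $\sG_x$-orbit in $\tV_s$.

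Let $\lambda$ be a $k$-cocharacter of $\sH_x$. For $\epsilon$ near $0$, it determines a point $y=x+\epsilon\lambda$ of $\Bd$. This point does not depend on the lift of $\lambda$ to $\bG$, so it is fixed by $\theta$. For a given $t$, and $\epsilon$ near $0$,
\begin{equation}\label{eq:move}
V_{y,t}/V_{x,t^+}=\sV_t(\epsilon\lambda\ge0)(k),\qquad V_{y,t^+}/V_{x,t^+}=\sV_t(\epsilon\lambda>0)(k).
\end{equation}

\begin{lemma}\label{lem:adapted}
Assume Hypothesis \ref{hyp:p}. Let $v\in\sV_s(k)$ be nonzero and degenerate. There is a $k$-cocharacter $\lambda$ of $\sH_x$ such that
\begin{enumerate}
\item $v$ is a weight vector for $\lambda$, of positive weight;
\item $\sV_{s+t}(\lambda>0)\subset\mathsf h_t\cdot v$ for all $t\in\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the grading.} We recall how the graded pieces are realized inside $\sG$; compare \cite[\S4]{RY} and \cite{Fi}. Over the maximal unramified extension, $\bG$ is quasi-split, and it is split by adjoining $\tau=\varpi^{1/m}$ for some $m$ prime to $p$. Choose a maximal split torus over the maximal unramified extension whose apartment contains $x$, and a Galois-stable pinning adapted to it.

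The pinning gives a point $x_0$ of the apartment and a model of the split group with special fiber $\sG$. The Galois group $\mu_m$ acts on $\sG$ by pinned automorphisms, and the split torus reduces to a torus $\mathsf S\subset\sG$. Let $\tV$ be $\Lie\sG$ or its dual, and let $\tV(a,i)$ be its weight spaces for $\mathsf S\times\mu_m$, indexed so that $\tau^i\tV(a,i)$ is Galois invariant. By tame descent,
\[
\tV_s=\bigoplus_{a(x-x_0)+i/m=s}\tau^i\,\tV(a,i).
\]
Let $\sD\subset\mathsf S\times\mu_m$ be the subgroup scheme whose character group is the image of the map $(a,i)\mapsto a(x-x_0)+i/m\in\RR/\ZZ$. Setting $\tau=1$ identifies $\tV_s$ and $\mathsf g_t$ with weight spaces of $\sD$, and $\sG_x$ with $(\sG^{\sD})^\circ$. These identifications respect the actions.

\emph{Step 2: a cocharacter of $\sG_x$.} Identify $\tV$ with $\Lie\sG$ as a $\sG$-module. Then $v$ is nilpotent. Fix a $\mu_m$-invariant length function on cocharacters. We use three results, stated as Propositions 6, 13 and 16 of \cite{Mc}.
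\begin{itemize}
\item The stabilizer $\sG^v$ is smooth.
\item (Kempf, Rousseau.) The optimal cocharacters for $v$ define one parabolic subgroup, which contains $\sG^v$. Those of a given length are conjugate under its unipotent radical $\sU$.
\item (Premet \cite{Pr}.) There is an optimal cocharacter $\lambda_0$ for which $v$ has weight $2$.
\end{itemize}
The orthogonal complement of $[\Lie\sG,v]$ is $\Lie\sG^v$, on which the weights of $\lambda_0$ are $\ge0$. Hence
\begin{equation}\label{eq:trans}
\tV(\lambda_0>0)\subset(\Lie\sG)\cdot v .
\end{equation}

Let $\sN$ be the scheme-theoretic stabilizer of the line $\bar kv$ in $\sG\rtimes\mu_m$. It contains $\sD$. It is smooth, being an extension of $\mathbb G_m$ by the stabilizer of $v$. The group $\sR=\sG^v\cap\sU$ is smooth and unipotent \cite[Proposition 2.1.8]{CGP}, and it is normal in $\sN$.

For $n\in\sN(\bar k)$, the cocharacter $n\lambda_0n^{-1}$ is again optimal and gives $v$ weight $2$. So it equals $u\lambda_0u^{-1}$ with $u\in\sU$. Then $u^{-1}v$ has weight $2$ for $\lambda_0$ and lies in $v+\tV(\lambda_0>2)$, which forces $u\in\sR$. Thus $\sN=\sR\rtimes Z_{\sN}(\lambda_0)$.

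Now $\sD$ and its projection to $Z_{\sN}(\lambda_0)$ are two complements to $\sR$ in $\sR\sD$. As $\sD$ is of multiplicative type and $\sR$ is smooth and unipotent, they are conjugate under $\sR(\bar k)$ by \cite[Expos\'e XVII, Th\'eor\`eme 5.1.1]{SGA}. After conjugating $\lambda_0$ by an element of $\sR(\bar k)$, we may assume that it commutes with $\sD$. It is then a cocharacter of $\sG_x$. Taking weight spaces of $\sD$ in \eqref{eq:trans}, we get $\tV_{s+t}(\lambda_0>0)\subset\mathsf g_t\cdot v$ for all $t$.

\emph{Step 3: averaging.} Let $\sN_x$ be the identity component of the reduced stabilizer of $\bar kv$ in $\sG_x$. It is defined over $k$. It is stable under $\theta$, because $\theta v=-v$. Call a cocharacter of $\sN_x$ \emph{adapted} if its weight on $v$ is positive and its weights on all the quotients $\tV_{s+t}/\mathsf g_tv$ are $\le0$.

By Step 2, adapted cocharacters exist. They are permuted by conjugation in $\sN_x$, by $\theta$ and by Frobenius. A sum of adapted cocharacters of one torus is adapted. By \cite[Theorem 7.5]{St}, $\sN_x$ has a $\theta$-stable maximal torus. Choose an adapted $\lambda_1$ in it. Then $\lambda_1+\theta\lambda_1$ is an adapted cocharacter of $(\sN_x^\theta)^\circ$. Conjugate it into a maximal torus of $(\sN_x^\theta)^\circ$ defined over $k$, and let $\lambda$ be the sum of its Frobenius conjugates. Then $\lambda$ is an adapted $k$-cocharacter of $\sH_x$. Taking $(-1)$-eigenspaces of $\theta$ gives (2).
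\end{proof}

\subsection{Cocenters of the tangent space}

We assume Hypotheses \ref{hyp:p} and \ref{hyp:chi} in this subsection. An index $r$ is a real number or a symbol $t^+$, where $s<t^+$ means $s\le t$.

\begin{definition}
Put $D_r=\sum_{x\in\Bd^\theta}C_c(V/V_{x,r})$. Let $Q_r$ be the quotient of $D_r$ by the span of
\begin{enumerate}
\item the functions $hf-\chi(h)f$, with $h\in H$ and $f\in D_r$;
\item the functions $\one_{u+V_{x,r}}$, where $u\in V_{x,s}$ for some real $s<r$ and the image of $u$ in $\sV_s$ is not degenerate.
\end{enumerate}
Let $Q(\nil)$ be the quotient of $C_c^\infty(\nil)$ by the relations of type (1).
\end{definition}

For $r\le r'$, the inclusion $D_r\subset D_{r'}$ induces a map $Q_r\to Q_{r'}$. Separately, multiplication by $\varpi$ on $V$ induces an isomorphism $Q_r\cong Q_{r+1}$.

\begin{lemma}\label{lem:limit}
Restriction to $\nil$ induces an isomorphism $\varinjlim Q_r\cong Q(\nil)$.
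\end{lemma}

\begin{proof}
It suffices to show that the nondegenerate cosets $u+V_{x,s^+}$ cover exactly $V\setminus\nil$.

Suppose $u\in V_{x,s}\cap V_{y,s^+}$. In an apartment containing $x$ and $y$, the image of $u$ in $\sV_s$ involves only weights that are positive on $y-x$. So this image is degenerate. Hence a nondegenerate coset misses $\nil$.

Conversely, let $u\notin\nil$. By (C), there is a largest $s$ with $u\in V_s$, say $u\in V_{x,s}$. If its image were degenerate, then Lemma \ref{lem:adapted}(1) and \eqref{eq:move} would give $u\in V_{y,s^+}$ for some $y\in\Bd^\theta$. This contradicts the choice of $s$.
\end{proof}

\begin{lemma}\label{lem:span}
For $r\in\RR$, the module $Q_{r^+}$ is finitely generated. It is spanned by the functions $\one_{u+V_{x,r^+}}$ with $x\in\Bd^\theta$ and $u\in V_{x,r}$.
\end{lemma}

\begin{proof}
For $s\le r$, let $M(s)\subset Q_{r^+}$ be spanned by the $\one_{u+V_{x,r^+}}$ with $x\in\Bd^\theta$ and $u\in V_{x,s}$. These submodules decrease as $s$ grows, and their union is $Q_{r^+}$. By (C), each $M(s)$ is finitely generated, and $M(s-\epsilon)=M(s)$ for small $\epsilon>0$.

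Let $s<r$ and $u\in V_{x,s}$, with image $v\in\sV_s$. We claim that $\one_{u+V_{x,r^+}}$ lies in $M(s')$ for some $s'>s$. This is clear if $v$ is zero or nondegenerate. Otherwise take $\lambda$ from Lemma \ref{lem:adapted}, and put $y=x+\epsilon\lambda$ with $\epsilon>0$ small. By \eqref{eq:move}, $u\in V_{y,s^+}$.

Put $t=r-s$. Since $p$ is odd, $H\cap G_{x,t}$ maps onto $\mathsf h_t(k)$ under the Moy--Prasad isomorphism. An element with image $Z$ sends $u$ to $u+Z\cdot v$ modulo $V_{x,r^+}$; see \cite[\S1.6]{Ad}. By Lemma \ref{lem:adapted}(2) and \eqref{eq:move}, all cosets of $V_{x,r^+}$ in $u+V_{y,r^+}$ are therefore conjugate under $H\cap G_{x,t}$. The character $\chi$ is trivial on this group. So in $Q_{r^+}$,
\[
\one_{u+V_{x,r^+}}=[V_{y,r^+}:V_{x,r^+}]^{-1}\,\one_{u+V_{y,r^+}} ,
\]
which proves the claim.

By finite generation, $M(s)=M(s')$ for some $s'>s$. Thus $s\mapsto M(s)$ is locally constant on $(-\infty,r]$, and $Q_{r^+}=M(r)$.
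\end{proof}

\begin{lemma}\label{lem:surj}
For $r\in\RR$, the map $Q_r\to Q_{r^+}$ is surjective.
\end{lemma}

\begin{proof}
Let $I$ be the image, and fix $x\in\Bd^\theta$. For $v\in\sV_r(k)$, let $[v]\in Q_{r^+}$ be the class of the characteristic function of the coset $v$. By Lemma \ref{lem:span}, it suffices to prove that $[v]\in I$. If $v$ is nondegenerate, then $[v]=0$. For degenerate $v$, we use descending induction on $\dim\sH_xv$.

Take $\lambda$ from Lemma \ref{lem:adapted}, and let $a>0$ be the weight of $v$. If $v=0$, take $\lambda=0$ and $a=1$. Put $y=x-\epsilon\lambda$ with $\epsilon>0$ small. By \eqref{eq:move}, the preimage of $\Sigma=v+\sV_r(\lambda\le0)(k)$ in $V_{x,r}$ is a coset of $V_{y,r}$. Hence
\begin{equation}\label{eq:sum}
\sum_{w\in\Sigma}[w]\in I .
\end{equation}

Let $w\in\Sigma$ be degenerate. By Lemma \ref{lem:adapted}(1), its $\sH_x$-orbit is stable under nonzero scalars. The action $t*w=t^a\lambda(t)^{-1}w$ contracts $w$ to $v$ as $t\to0$, so $v$ lies in the closure of this orbit. If $w\notin\sH_xv$, then the orbit of $w$ has larger dimension, and $[w]\in I$ by induction.

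Suppose that $w\in\sH_xv$. Let $\mathsf P=P(\lambda)\subset\sH_x$, and let $\sU^-$ be the unipotent radical of $P(-\lambda)\subset\sH_x$. The set $\sU^-\mathsf Pv$ is an open neighborhood of $v$ in the orbit, and it is stable under $*$. So $w=ubv$ with $u\in\sU^-$ and $b\in\mathsf P$. Now
\[
u^{-1}w\in v+\sV_r(\lambda<a),\qquad bv\in\sV_r(\lambda\ge a).
\]
These two vectors are equal, so $w=uv$.

The stabilizer of $v$ in $\sU^-$ is normalized by $\lambda$, so it is connected. By Lang's theorem we may take $u\in\sU^-(k)$. Since $p$ is odd, $u$ lifts to $H\cap G_{y,0^+}$. Hence $[w]=[v]$.

The elements $u\in\sU^-(k)$ with $uv\in\Sigma$ form a subgroup, because $\sV_r(\lambda\le0)$ is stable under $\sU^-$. Thus $\Sigma\cap\sH_xv$ is an orbit of a $p$-group, say of size $p^l$. Now \eqref{eq:sum} gives $p^l[v]\in I$.
\end{proof}

\begin{theorem}\label{thm:hom}
Assume Hypotheses \ref{hyp:p} and \ref{hyp:chi}. For every $r\in\RR$, restriction to $\nil$ is an isomorphism $Q_r\cong Q(\nil)$ of finitely generated $R$-modules.
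\end{theorem}

\begin{proof}
Fix $r\in\RR$. By (C), $D_{r^+}=D_{r+\epsilon}$ for small $\epsilon>0$. There are finitely many lattices $V_{x,r}$ up to $H$-conjugacy, so also $D_{r-\epsilon}=D_r$ for small $\epsilon>0$. Together with Lemma \ref{lem:surj}, this shows that $Q_a\to Q_b$ is surjective whenever $r-\epsilon\le a\le b\le r+\epsilon$. By the compactness of intervals, $Q_a\to Q_b$ is surjective for all real $a\le b$.

In particular $Q_r$ is a quotient of $Q_{(r-1)^+}$, so it is finitely generated by Lemma \ref{lem:span}. For every integer $n\ge0$, the map $Q_r\to Q_{r+n}$ is then a surjection between isomorphic Noetherian modules. Hence it is bijective. Now apply Lemma \ref{lem:limit}.
\end{proof}

\subsection{Theorem B}\label{subsec:char}

We now assume all three hypotheses, and we let $R$ be an algebraically closed field. Put $\fs_{\rho^+}=\bigcup_{x\in\Bd^\theta}\fs_{x,\rho^+}$. This set equals $\fs\cap\fg_{\rho^+}$: if $X\in\fs$ lies in $\fg_{x,\rho^+}$, then it also lies in $\fg_{z,\rho^+}$ for the midpoint $z$ of $[x,\theta x]$.

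\begin{lemma}\label{lem:chart}
Let $x\in\Bd^\theta$. The map $\varepsilon(X)=e(X)H$ is a bijection from $\fs_{x,\rho^+}$ onto $G_{x,\rho^+}H/H$. For $s>\rho$, it takes cosets of $\fs_{x,s}$ onto orbits of $G_{x,s}$. Moreover, if $Z\in\fg_{x,s}$ has component $Z_\fs$ in $\fs$, then
\[
e(Z)\,\varepsilon(X)\in G_{x,s^+}\,\varepsilon(X+Z_\fs).
\]
\end{lemma}

\begin{proof}
The group $G_{x,s}/G_{x,s^+}$ is central in $G_{x,\rho^+}/G_{x,s^+}$. Since $p$ is odd, the image of $H\cap G_{x,s}$ in it is the image of $\fh\cap\fg_{x,s}$. With Hypothesis \ref{hyp:exp}, this gives the displayed formula. It also shows that $\fs_{x,s}/\fs_{x,s^+}$ acts simply transitively on the set of $G_{x,s^+}$-orbits in $G_{x,s}\,\varepsilon(X)$. By induction on the jumps $s$ of the filtration, $\varepsilon$ induces bijections
\[
\fs_{x,\rho^+}/\fs_{x,s}\longrightarrow G_{x,s}\backslash G_{x,\rho^+}H/H .
\]
Passing to the limit proves the remaining assertions.
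\end{proof}

Let $\pi$ be an admissible representation of $G$ that is generated by its $G_{y,\rho^+}$-fixed vectors, for $y\in\Bd$. For example, $\pi$ may be irreducible of depth $\rho$. Let $\ell\in\operatorname{Hom}_H(\pi,\chi_1)$. Let $\eta$ be a generalized vector of $\pi$, that is, a linear form on the contragredient, such that $\pi(h)\eta=\chi_2(h)\eta$ for $h\in H$. The \emph{relative character} attached to these data is the generalized function $g\mapsto\ell(\pi(g)\eta)$. Its pullback by $e$ is the distribution
\[
\Theta(\varphi)=\ell(\eta_\varphi),\qquad\eta_\varphi=\int_\fs\varphi(X)\,\pi(e(X))\eta\ dX\qquad\bigl(\varphi\in C_c^\infty(\fs_{\rho^+})\bigr).
\]
To see that this is defined, note that $\eta$ is fixed by $H\cap G_{x,\rho^+}$. By Lemma \ref{lem:chart}, $\varepsilon$ carries Haar measure on $\fs_{x,\rho^+}$ to a $G_{x,\rho^+}$-invariant measure. So $\eta_\varphi$ is smooth, and it lies in $\pi$ by admissibility. The equivariance of $e$ gives $\Theta(h\varphi)=\chi(h)\Theta(\varphi)$ for $h\in H$.

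Fix a character $\psi:F\to R^\times$ that is trivial on $\varpi\mathcal O$ but not on $\mathcal O$. For $f\in C_c^\infty(\fs^*)$, put $\hat f(X)=\int f(u)\psi(\langle u,X\rangle)\,du$.

\begin{theorem}\label{thm:germ}
Assume the hypotheses of \S\ref{subsec:hyp}. There is a unique distribution $T$ on the nilpotent cone of $\fs^*$, transforming under $H$ by $\chi$, such that
\[
\Theta(\hat f)=T(f)
\]
for every $f\in C_c^\infty(\fs^*)$ whose Fourier transform is supported in $\fs\cap\fg_{\rho^+}$.
\end{theorem}

\begin{proof}
Take $V=\fs^*$. The Fourier transform is an $H$-equivariant bijection from $D_{-\rho}$ onto $C_c^\infty(\fs_{\rho^+})$. By Theorem \ref{thm:hom}, it suffices to show that $f\mapsto\Theta(\hat f)$ factors through $Q_{-\rho}$. Only the relations of type (2) need to be checked.

Let $f=\one_{u+V_{x,-\rho}}$, with $u\in V_{x,-s}$ and $s>\rho$. Then $\hat f$ is a multiple of
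\[
\varphi(X)=\psi(\langle u,X\rangle)\,\one_{\fs_{x,\rho^+}}(X).
\]
Let $\psi_u$ be the character $e(Z)\mapsto\psi(\langle u,Z\rangle)$ of $G_{x,s}/G_{x,s^+}$. By Lemma \ref{lem:chart}, the vector $\eta_\varphi$ transforms under $G_{x,s}$ by $\psi_u^{-1}$.

Suppose that $\eta_\varphi\neq0$. We argue as in \cite{MP}. For some $y\in\Bd$, the projection of $\pi^{G_{y,\rho^+}}$ to the $\psi_u^{-1}$-isotypic part of $\pi$ is nonzero. So $\psi_u$ is trivial on $G_{x,s}\cap G_{y,s}$. Choose an apartment containing $x$ and $y$. The image of $G_{x,s}\cap G_{y,s}$ in $\fg_{x,s}/\fg_{x,s^+}$ is the sum of the weight spaces whose weight is $\ge0$ on $y-x$. Therefore the image of $u$ in $\sV_{-s}$ involves only weights that are positive on $y-x$, and it is degenerate. Thus $\Theta(\hat f)=0$ whenever this image is nondegenerate.
\end{proof}

\section{\bf Examples}\label{sec:ex}

In this section $R=\mathbb C$ and all characters $\chi_i$ are trivial.

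\subsection{The split torus in $GL_2$}\label{subsec:torus}

Let $G=GL_2(F)$ with $p$ odd, and let $H$ be the diagonal torus. Then $\fs\cong F^2$, and $H$ acts through $t\cdot(a,b)=(ta,t^{-1}b)$. The cone $\nil=\{ab=0\}$ consists of three orbits.

Give $\mathcal O^\times$ volume $1$, and put
\[
T_1(f)=\int_{F^\times}\bigl(f(a,0)-f(0)\one_{\mathcal O}(a)\bigr)\,d^\times a .
\]
Define $T_2$ in the same way on the other axis. The element $t=\varpi$ changes $T_1$ and $T_2$ by opposite nonzero multiples of the Dirac measure at $0$. So the invariant distributions on $\nil$ are spanned by the Dirac measure and $T_1+T_2$.

Thus the modules $Q_r$ in Theorem \ref{thm:hom} have dimension $2$, although there are three nilpotent orbits. In particular, the bases of \cite{De} and \cite{HK}, which are indexed by orbits, have no direct analogue for symmetric spaces.

\subsection{The pair $(GL_3\times GL_2,\,GL_2)$}

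Embed $GL_2$ in $GL_3$ by letting it act on the first and third coordinates. Let $G=GL_3(F)\times GL_2(F)$, and let $H$ be the diagonal copy of $GL_2(F)$. This is a spherical pair of Gan--Gross--Prasad type. Put $K=GL_3(\mathcal O)\times GL_2(\mathcal O)$.

\begin{proposition}\label{prop:GGP}
The $H\times H$-invariant distributions on $G$ supported in $HKH$ restrict to an infinite dimensional space of linear forms on $C_c(K\backslash G/K)$.
\end{proposition}

\begin{proof}
The map $(g,h)\mapsto gh^{-1}$ identifies $G/H$ with $GL_3(F)$, on which $H$ acts by conjugation. It suffices to find infinitely many $H$-invariant measures on $GL_3(F)$ that are supported on the $H$-conjugates of $GL_3(\mathcal O)$ and are linearly independent on the spherical Hecke algebra.

For $m\ge1$, put
\[
n_m(a,b)=\begin{pmatrix}1&a&\varpi^mab\\0&1&b\\0&0&1\end{pmatrix}
\]
and
\[
\nu_m(f)=\int_{GL_2(\mathcal O)}\int_{F^2}f\bigl(\kappa\,n_m(a,b)\,\kappa^{-1}\bigr)\,da\,db\,d\kappa .
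\]
The integrand has compact support. The upper unipotent subgroup of $GL_2$ centralizes $n_m(a,b)$. The element $\operatorname{diag}(t_1,t_2)$ conjugates it to $n_m(t_1a,t_2^{-1}b)$, and so scales $da\,db$ by $|t_1/t_2|$. This is the modulus character of the Borel subgroup of $GL_2$. By the Iwasawa decomposition, $\nu_m$ is $H$-invariant. Taking $t_1$ small and $t_2$ large shows that each $n_m(a,b)$ is $H$-conjugate into $GL_3(\mathcal O)$.

Write $\|g\|$ for the largest absolute value of an entry of $g$. For $n=n_m(a,b)$ we have
\[
\|n\|=\max(1,|a|,|b|,q^{-m}|ab|),\qquad\|n^{-1}\|=\max(1,|a|,|b|,|ab|).
\]
In particular $\|n^{-1}\|\le q^m\|n\|$. Let $f_j$ be the characteristic function of
\[
\{g\in GL_3(F):\|g\|=q^j,\ \|g^{-1}\|=q^{2j}\}.
\]
It lies in the spherical Hecke algebra. We have $\nu_m(f_j)=0$ for $j>m$. On the other hand, the region $|a|=|b|=q^m$ shows that $\nu_m(f_m)>0$. Hence the $\nu_m$ are linearly independent on the span of the $f_j$.
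\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J. D. Adler, \emph{Refined anisotropic $K$-types and supercuspidal representations}, Pacific J. Math. \textbf{185} (1998), 1--32.

\bibitem{AK} J. D. Adler and J. Korman, \emph{The local character expansion near a tame, semisimple element}, Amer. J. Math. \textbf{129} (2007), 381--403.

\bibitem{AGS} A. Aizenbud, D. Gourevitch and E. Sayag, \emph{$\mathfrak z$-finite distributions on $p$-adic groups}, Adv. Math. \textbf{285} (2015), 1376--1414.

\bibitem{BM1} D. Barbasch and A. Moy, \emph{Local character expansions}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{30} (1997), 553--567.

\bibitem{BM2} D. Barbasch and A. Moy, \emph{A new proof of the Howe conjecture}, J. Amer. Math. Soc. \textbf{13} (2000), 639--650.

\bibitem{BO} Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric spaces}, Int. Math. Res. Not. IMRN (2007), Art. ID rnm121.

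\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{CO} D. Ciubotaru and E. Okada, \emph{Local character expansions and asymptotic cones over finite fields}, arXiv:2307.06780.

\bibitem{Cl} L. Clozel, \emph{Orbital integrals on $p$-adic groups: a proof of the Howe conjecture}, Ann. of Math. (2) \textbf{129} (1989), 237--251.

\bibitem{CGP} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem{De} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 391--422.

\bibitem{DS} P. Delorme and V. S\'echerre, \emph{An analogue of the Cartan decomposition for $p$-adic symmetric spaces of split $p$-adic reductive groups}, Pacific J. Math. \textbf{251} (2011), 1--21.

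\bibitem{SGA} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes II (SGA 3)}, Lecture Notes in Math. 152, Springer, 1970.

\bibitem{Fi} J. Fintzen, \emph{On the Moy--Prasad filtration}, J. Eur. Math. Soc. \textbf{23} (2021), 4009--4063.

\bibitem{Hak} J. Hakim, \emph{Admissible distributions on $p$-adic symmetric spaces}, J. Reine Angew. Math. \textbf{455} (1994), 1--19.

\bibitem{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S. DeBacker and P. J. Sally, Jr., Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

\bibitem{He} X. He, \emph{Cocenters of $p$-adic groups, I: Newton decomposition}, arXiv:1610.04791.

\bibitem{HK} X. He and J.-L. Kim, \emph{Jordan decompositions of cocenters of reductive $p$-adic groups}, arXiv preprint, October 2017.

\bibitem{HW} A. G. Helminck and S. P. Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. \textbf{99} (1993), 26--96.

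\bibitem{Ho1} R. Howe, \emph{Two conjectures about reductive $p$-adic groups}, Proc. Sympos. Pure Math. \textbf{26} (1973), 377--380.

\bibitem{Ho2} R. Howe, \emph{The Fourier transform and germs of characters (case of $Gl_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974), 305--322.

\bibitem{KT} S. Kato and K. Takano, \emph{Subrepresentation theorem for $p$-adic symmetric spaces}, Int. Math. Res. Not. IMRN (2008), Art. ID rnn028.

\bibitem{La} N. Lagier, \emph{Terme constant de fonctions sur un espace sym\'etrique r\'eductif $p$-adique}, J. Funct. Anal. \textbf{254} (2008), 1088--1145.

\bibitem{Mc} G. J. McNinch, \emph{Nilpotent orbits over ground fields of good characteristic}, Math. Ann. \textbf{329} (2004), 49--85; numbering as in arXiv:math/0209151.

\bibitem{MP} A. Moy and G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

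\bibitem{PY} G. Prasad and J.-K. Yu, \emph{On finite group actions on reductive groups and buildings}, Invent. Math. \textbf{147} (2002), 545--560.

\bibitem{Pr} A. Premet, \emph{Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra \textbf{260} (2003), 338--366.

\bibitem{RR} C. Rader and S. Rallis, \emph{Spherical characters on $p$-adic symmetric spaces}, Amer. J. Math. \textbf{118} (1996), 91--178.

\bibitem{RY} M. Reeder and J.-K. Yu, \emph{Epipelagic representations and invariant theory}, J. Amer. Math. Soc. \textbf{27} (2014), 437--477.

\bibitem{St} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem{Ts} C.-C. Tsai, \emph{Local characters of mod-$\ell$ representations of a $p$-adic reductive group}, arXiv:2510.20509.

\bibitem{Wa} J.-L. Waldspurger, \emph{Homog\'en\'eit\'e de certaines distributions sur les groupes $p$-adiques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{81} (1995), 25--72.

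\bibitem{Zh} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. \textbf{27} (2014), 541--612.

\end{thebibliography}

\end{document}
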